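\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tp}{{\rm TP}}
\newcommand{\mk}{\mathcal{K}}
\newcommand{\mcu}{\mathcal{U}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title{\LARGE Generalized transportation cost spaces of type $2$ over Lie groups and buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ostrovska and Ostrovskii (2019) asked which metric spaces carry a generalized
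transportation cost space of nontrivial cotype. We study the bilipschitz form of
this question and obtain a stronger conclusion, type $2$ together with any
prescribed cotype $q>2$, for the following spaces: (1) all connected Lie groups
with left-invariant Riemannian metrics, and all homogeneous Riemannian manifolds;
(2) all metric spaces of finite Lipschitz dimension, including Euclidean
buildings; (3) polycyclic groups and higher rank lattices such as $SL_n(\Z)$.
As consequences, every polycyclic group acts isometrically with undistorted
orbits on a Banach space of type $2$, and Lafforgue's expanders, which embed
coarsely into no space of nontrivial type, have arbitrarily large balls that
embed into a space of type $2$ with bounded distortion.
\end{abstract}

\section{Introduction}

\subsection{Definitions}

All Banach spaces are real. Let $(M,d)$ be a metric space with a base point $O$,
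and let $\tp(M)$ be the space of finitely supported functions $f:M\to\R$ with zero
sum. Following \cite{MPV08,OO19}, each set $\mk$ of $1$-Lipschitz functions on $M$
defines a seminorm
\[
\|f\|_\mk=\sup_{l\in\mk}\Big|\sum_{x\in M}l(x)f(x)\Big|.
\]
The associated Banach space $\tp_\mk(M)$ is a {\it generalized transportation cost
space}. The usual transportation cost space corresponds to the set of all
$1$-Lipschitz functions. For $D\ge1$ we consider two conditions on a set $\mk$ of
functions.\medskip

\noindent{\bf A.} Each member of $\mk$ is $1$-Lipschitz.\smallskip

\noindent{\bf B}$_D$. Given $x,y\in M$, some $l\in\mk$ satisfies
$|l(x)-l(y)|\ge d(x,y)/D$.\medskip

Under these conditions the map $x\mapsto\1_x-\1_O$ embeds $M$ into $\tp_\mk(M)$ with
distortion at most $D$. The isometric case $D=1$ is the one studied in \cite{OO19}.

A Banach space has {\it type} $p$, respectively {\it cotype} $q$, if the first,
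respectively the second, of the inequalities
\[
\Big(\mathbb{E}\Big\|\sum_i\ep_ix_i\Big\|^2\Big)^{\frac12}\le T\Big(\sum_i\|x_i\|^p\Big)^{\frac1p},
\qquad
\Big(\sum_i\|x_i\|^q\Big)^{\frac1q}\le T\Big(\mathbb{E}\Big\|\sum_i\ep_ix_i\Big\|^2\Big)^{\frac12}
\]
holds for some $T$ and all finite sequences $(x_i)$. Here the $\ep_i$ are independent
random signs. Type $p>1$ and cotype $q<\infty$ are called {\it nontrivial}. We call
a pair $(p,q)$ {\it admissible} if $1<p\le2\le q<\infty$ and $p<q$.

The {\it $s$-components} of a subset of $M$ are its maximal subsets in which any two
points are joined by a chain with steps at most $s$. A Lipschitz map $\varphi:M\to N$
is {\it Lipschitz light} \cite{CK13} if there is $c$ such that, whenever $V\subset N$ and
$\diam V\le s$, the $s$-components of $\varphi^{-1}(V)$ have diameter at most $cs$. The
space $M$ has {\it finite Lipschitz dimension} if it admits such a map into some $\R^n$.

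\subsection{Preliminaries}

We use three results of the linear theory.

\begin{theorem}[\cite{Jam64}]\label{T:James}
In each nonreflexive Banach space $Z$ there are vectors $\zeta_i$ and functionals
$\zeta_j^*$, $i,j\in\mathbb{N}$, such that $\|\zeta_i\|\le1$, $\|\zeta_j^*\|\le2$, and
$\zeta_j^*(\zeta_i)$ equals $1$ for $j\le i$ and $0$ for $j>i$.
\end{theorem}

\begin{theorem}[\cite{PX87}, see also {\cite[Chapter 12]{Pis16}}]\label{T:PX}
For each admissible pair $(p,q)$ there is a nonreflexive Banach space of type $p$ and
cotype $q$.
\end{theorem}

\begin{theorem}[\cite{Pis82}]\label{T:Quot}
If $W$ has type $p>1$ and cotype $q$, then all quotients of $W$ have type $p$ and cotype
$q$, with constants depending only on $W$.
\end{theorem}

For type, the last statement is elementary. For cotype it follows from the
$K$-convexity of $W$, which implies that $W^*$ and its subspaces have type $q/(q-1)$.

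We write $\ell_2(Z)$ for the $\ell_2$-sum of countably many copies of $Z$. It has the
same type and cotype as $Z$.

Every embedding into a Banach space yields a generalized transportation cost space.
Suppose that $F:M\to X$ satisfies $d(x,y)/D\le\|F(x)-F(y)\|\le d(x,y)$. Then
$\mk=\{x^*\circ F:\|x^*\|\le1\}$ satisfies {\bf A} and {\bf B}$_D$, and
$\|f\|_\mk=\|\sum_xf(x)F(x)\|$. Hence $\tp_\mk(M)$ is isometric to a subspace of $X$.
This is the argument of \cite[Proposition 1.9]{OO19}.

\subsection{Statement of results}

Locally finite metric spaces embed with bounded distortion into every Banach space
of trivial cotype \cite{BL08}. Ostrovska and Ostrovskii \cite[Section 1.4]{OO19}
therefore proposed to determine the spaces $M$ for which some $\tp_\mk(M)$ has
nontrivial cotype. Our main result treats, up to bounded distortion, the principal
homogeneous geometries.

\begin{theorem}\label{T:Main}
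Let $(p,q)$ be admissible, and let $M$ be one of the following.
\begin{itemize}
\item[{\bf (1)}] A connected homogeneous Riemannian manifold, for example a connected
Lie group with a left-invariant Riemannian metric, or a symmetric space.
\item[{\bf (2)}] A metric space of finite Lipschitz dimension, for example a Euclidean
building of finite rank.
\item[{\bf (3)}] A finitely generated group, with a word metric, that embeds
quasi-isometrically into a finite product of spaces from {\bf (1)} and {\bf (2)}.
\end{itemize}
Then $M$ admits a bilipschitz embedding into a Banach space of type $p$ and cotype $q$.
Equivalently, for some $D$ there is a set $\mk$ satisfying {\bf A} and {\bf B}$_D$ such
that $\tp_\mk(M)$ has type $p$ and cotype $q$.
\end{theorem}

Class {\bf (3)} contains the cocompact lattices in connected Lie groups and in $SL_n$
over a local field. It contains the polycyclic groups, since each of them has a finite
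index subgroup that is a cocompact lattice in a connected solvable Lie group
\cite[Theorem 4.28]{Rag72}. It also contains the irreducible lattices in connected
semisimple real Lie groups with finite center and rank at least $2$, since these are
undistorted \cite{LMR00}. The groups $SL_n(\Z)$, $n\ge3$, are examples.

The range of exponents cannot be enlarged, and the target cannot in general be
superreflexive. Indeed, the hyperbolic plane contains binary trees of all depths with
bounded distortion, so it embeds into no superreflexive space \cite{Bou86}. A space of
type $2$ and cotype $2$ is isomorphic to a Hilbert space \cite{Kwa72}.

In Section \ref{S:Groups} we derive two consequences.

\begin{corollary}\label{C:Action}
Let $(p,q)$ be admissible. Each polycyclic group $\Gamma$ acts by affine isometries on a
Banach space of type $p$ and cotype $q$ so that an orbit map is a bilipschitz embedding.
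In particular, $\Gamma$ has a left-invariant metric, bilipschitz equivalent to the word
metric, for which some $\mk$ satisfies {\bf A} and {\bf B}$_1$ and $\tp_\mk(\Gamma)$ has
type $p$ and cotype $q$.
\end{corollary}

Let $\Gamma$ be a cocompact lattice in $SL_3$ over a non-archimedean local field, and let
$(\Gamma_n)$ be a decreasing sequence of normal subgroups of finite index with trivial
intersection. Let $G_n$ be the Cayley graph of $\Gamma/\Gamma_n$ with respect to a fixed
finite generating set of $\Gamma$. Lafforgue \cite{Laf09} proved that the sequence $(G_n)$
embeds coarsely into no Banach space of nontrivial type. This obstruction cannot be seen
in balls.

\begin{corollary}\label{C:Laf}
There are a Banach space $X$ of type $2$, a constant $D$ and radii $R_n\to\infty$ such that
all balls of radius $R_n$ in $G_n$ embed into $X$ with distortion at most $D$.
\end{corollary}

The proof is organized as follows. In Section \ref{S:Slopes} we show that, for nontrivial
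type, one need not construct a Lipschitz map directly. It is enough to factor the matrix
of difference quotients of a separating family of functions. This also characterizes the
metric spaces that embed isometrically into a space of type $p$ (Corollary \ref{C:Crit}).

Section \ref{S:Factor} contains the main tool: a system of Lipschitz bump functions at
all scales factors through $\ell_2(Z)$ for every nonreflexive $Z$. In Section
\ref{S:Smooth} we apply it to the {\it derivatives} of bump functions and obtain a
general embedding theorem for spaces with {\it smooth covers}. Such covers are constructed
from Lipschitz light maps in Section \ref{S:Light}, and on Lie groups in Section
\ref{S:Lie}.

\subsection{Questions that remain open}

Theorem \ref{T:Main} does not settle the question of \cite{OO19} in full. Our embeddings
are bilipschitz, and they become isometric only after the metric is replaced by an
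equivalent one. Moreover, Corollary \ref{C:Crit} concerns type. Its proof does not apply to
cotype alone, because cotype does not pass to quotients.

\begin{problem}
Does every symmetric space, and every Euclidean building, admit an isometric embedding into
a Banach space of nontrivial cotype?
\end{problem}

\begin{problem}
Do the graphs $G_n$ embed with bounded distortion into a Banach space of nontrivial cotype?
\end{problem}

\subsection{Historical remarks}

Cheng and Liu \cite{CL26} recently proved that every separable metric space embeds coarsely
and uniformly into a Banach space of nontrivial cotype. They use transportation cost spaces
over snowflaked metrics, so their maps are not bilipschitz. Tessera \cite{Tes11} embedded
connected Lie groups into $L_p$ with a logarithmic loss at large distances. Some loss is
unavoidable in the classical spaces: the Heisenberg group has no bilipschitz embedding into
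$L_1$ \cite{CK10} or into a superreflexive space (see \cite{ANT13}).

The first nonreflexive space of type $2$ is due to James \cite{Jam78}. Bourgain \cite{Bou86}
introduced the use of Theorem \ref{T:James} in metric embeddings, in the case of binary trees.
Embeddings into all non-superreflexive spaces are also known for diamond and Laakso graphs
\cite{JS09} and for hyperbolic groups \cite{Ost14}. Cheeger and Kleiner \cite{CK13} proved that
a space admitting a Lipschitz light map into $\R$ embeds into $L_1$. Part {\bf (2)} of Theorem
\ref{T:Main} is a counterpart of their theorem for maps into $\R^n$.

Several of our tools have a known origin. Bump functions on colored covers go back to Assouad
\cite{Ass83}. The merging of covers across scales in Lemma \ref{L:Factor} follows an idea of Lang
and Schlichenmaier \cite{LS05}. The densities in Section \ref{S:Lie} are smooth versions of the
controlled F{\o}lner sets of \cite{Tes11}. Corollary \ref{C:Action} uses Gromov's averaging
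argument, see \cite{CTV07,NP11}.

\section{On slopes of Lipschitz functions}\label{S:Slopes}

Let $E$ be the set of ordered pairs of distinct points of $M$. We say that the {\it slopes} of a
family $\mk$ of functions {\it factor through} a Banach space $W$, with constants $\alpha$ and
$\beta$, if there are vectors $w_{xy}\in W$, $(x,y)\in E$, and functionals $w_l^*\in W^*$,
$l\in\mk$, such that
\[
\|w_{xy}\|\le\alpha,\qquad \|w_l^*\|\le\beta,\qquad
\frac{l(y)-l(x)}{d(x,y)}=w_l^*(w_{xy}).
\]
No relation between the vectors $w_{xy}$ is required.

\begin{proposition}\label{P:Slopes}
In this situation there are a quotient $X$ of $W$ and a map $F:M\to X$ such that, for all
$x,y\in M$,
\[
\frac1\beta\,\sup_{l\in\mk}|l(y)-l(x)|\le\|F(y)-F(x)\|\le\alpha\, d(x,y).
\]
\end{proposition}

\begin{proof}
Put $v_{xy}=d(x,y)w_{xy}$ and $v_{xx}=0$. Let $W_0$ be the closed linear span of the vectors
$v_{xy}+v_{yz}-v_{xz}$, where $x,y,z\in M$. Set $X=W/W_0$ and $F(x)=v_{Ox}+W_0$.

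Then $F(y)-F(x)=v_{xy}+W_0$, which gives the upper estimate. Since $w_l^*(v_{xy})=l(y)-l(x)$,
the functional $w_l^*$ vanishes on $W_0$. It therefore defines a functional on $X$ of norm at
most $\beta$, whose value at $F(y)-F(x)$ is $l(y)-l(x)$. This gives the lower estimate.
\end{proof}

\begin{corollary}\label{C:Crit}
Let $1<p\le2$ and $D\ge1$. A metric space embeds with distortion at most $D$ into a Banach space
of type $p$ if and only if it has a set $\mk$ satisfying {\bf A} and {\bf B}$_D$ whose slopes
factor through a Banach space of type $p$.
\end{corollary}

\begin{proof}
Given a $1$-Lipschitz embedding $F:M\to W$ of distortion at most $D$, take
$w_{xy}=(F(y)-F(x))/d(x,y)$ and $\mk=\{x^*\circ F:\|x^*\|\le1\}$.

Conversely, take $X$ and $F$ from Proposition \ref{P:Slopes}. The space $X$ has type $p$. Give it
the equivalent norm $\max\{\|\xi\|/\alpha,\ \sup_l|w_l^*(\xi)|\}$. By {\bf A} and {\bf B}$_D$, the new
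norm of $F(y)-F(x)$ lies between $d(x,y)/D$ and $d(x,y)$.
\end{proof}

\section{Factorization of bump functions}\label{S:Factor}

In this section $M$ is finite, $C\ge1$, and $t_j=(4C)^j$ for $j\in\Z$. We are given a countable index
set. Each index $u$ has a {\it level} $j(u)\in\Z$, a nonempty set $S_u\subset M$, and a function
$b_u:M\to[-1,1]$ vanishing outside $S_u$. We assume that
\begin{itemize}
\item[(a)] $\diam S_u\le Ct_{j(u)}$;
\item[(b)] if $u\ne u'$ have the same level $j$, then $d(x,x')>t_j$ for all $x\in S_u$ and
$x'\in S_{u'}$;
\item[(c)] $|b_u(x)-b_u(y)|\le d(x,y)/t_{j(u)}$ for all $x,y\in M$.
\end{itemize}

\begin{lemma}\label{L:Factor}
Let $Z$ be nonreflexive. There are vectors $z_{xy}\in\ell_2(Z)$, $(x,y)\in E$, and functionals $\eta_u$
on $\ell_2(Z)$ such that $\|z_{xy}\|\le\sqrt2$, $\|\eta_u\|\le24$, and
\[
\eta_u(z_{xy})=\begin{cases} b_u(x)&\hbox{ if }d(x,y)\le t_{j(u)},\\ 0&\hbox{ otherwise.}\end{cases}
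\]
\end{lemma}

\begin{proof}
We expand each $b_u$ into a rapidly convergent sum of pieces whose level sets can be arranged as
intervals of linear orders. Theorem \ref{T:James} then represents these intervals.\medskip

{\bf (i)} {\it Nested partitions.} Let $\mathcal{P}_j$ be the finest partition of $M$ in which each
$S_u$ with $j(u)\le j$ lies in one cell. Then $\mathcal{P}_{j-1}$ refines $\mathcal{P}_j$. By (a),
$\mathcal{P}_j$ consists of singletons when $j$ is sufficiently negative.

We claim that the cells of $\mathcal{P}_j$ have diameter at most $2Ct_j$. Assume this for $j-1$, so
that the cells of $\mathcal{P}_{j-1}$ have diameter at most $t_j/2$. For $u$ of level $j$, let $Q_u$ be
the union of the cells of $\mathcal{P}_{j-1}$ that meet $S_u$. By (b), no cell meets two sets $S_u$ of
level $j$. Hence the sets $Q_u$ of level $j$ are disjoint, and $\mathcal{P}_j$ consists of these sets
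and of the remaining cells of $\mathcal{P}_{j-1}$. Finally, $\diam Q_u\le Ct_j+t_j\le2Ct_j$. This proves
the claim.\medskip

{\bf (ii)} {\it Expansion.} Choose a point in each cell of $\mathcal{P}_j$, and let $\pi_j(x)$ be the
point chosen in the cell of $x$. For $u$ of level $j$ define
\[
c_{u,1}=b_u\circ\pi_{j-1},\qquad c_{u,k}=b_u\circ\pi_{j-k}-b_u\circ\pi_{j-k+1}\quad(k\ge2).
\]
Then $b_u=\sum_kc_{u,k}$, and only finitely many terms are nonzero. The function $c_{u,k}$ vanishes
outside $Q_u$ and is constant on each cell of $\mathcal{P}_{j-k}$. Also,
\begin{equation}\label{E:Decay}
|c_{u,k}|\le\ep_k:=2^{1-k}.
\end{equation}
This is clear for $k=1$. For $k\ge2$, the points $\pi_{j-k}(x)$ and $\pi_{j-k+1}(x)$ lie in one cell of
$\mathcal{P}_{j-k+1}$. So (c) and {\bf (i)} give $|c_{u,k}|\le2C(4C)^{1-k}\le2^{1-k}$.\medskip

{\bf (iii)} {\it Linear orders.} Fix $k\ge1$ and a residue $a$ modulo $k$. For $j(u)\equiv a\pmod k$ and
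$s\in\R$, put
\[
E_u(s)=\{(x,y)\in E:\ x\in Q_u,\ c_{u,k}(x)>s,\ d(x,y)\le t_{j(u)}\}.
\]
We check that any two of these sets are nested or disjoint. Sets with the same index $u$ are nested.
Sets with different indices of the same level are disjoint.

In the remaining case we may assume that $j(u')\le j(u)-k$. Then $Q_{u'}$ lies in one cell of
$\mathcal{P}_{j(u)-k}$. So the condition ``$x\in Q_u$ and $c_{u,k}(x)>s$'' holds either for all
$x\in Q_{u'}$ or for none. In the first case $E_{u'}(s')\subset E_u(s)$, since $t_{j(u')}\le t_{j(u)}$.
In the second case the two sets are disjoint.

Consequently, the finite set $E$ has an enumeration $n_{k,a}:E\to\{1,\dots,|E|\}$ in which all the sets
$E_u(s)$ are intervals. To obtain it, list the maximal proper subsets in this family one after another,
then list the remaining elements, and repeat the procedure inside each subset.

By Theorem \ref{T:James}, the indicator of an interval $\{i_0,\dots,i_1\}$ is the function
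$i\mapsto(\zeta_{i_0}^*-\zeta_{i_1+1}^*)(\zeta_i)$. The functional here has norm at most $4$. By
\eqref{E:Decay}, for $e=(x,y)\in E$ we have
\[
c_{u,k}(x)\,\1_{\{d(x,y)\le t_{j(u)}\}}
=\int_{-\ep_k}^{\ep_k}\1_{E_u(s)}(e)\,ds-\ep_k\1_{E_u(-2\ep_k)}(e).
\]
Therefore the left-hand side equals $\eta_{u,k}(\zeta_{n_{k,a}(e)})$ for some $\eta_{u,k}\in Z^*$ with
$\|\eta_{u,k}\|\le12\ep_k$.\medskip

{\bf (iv)} {\it Summation.} Index the coordinates of $\ell_2(Z)$ by the pairs $(k,a)$. Let $z_e$ have
coordinate $2^{-k/2}\zeta_{n_{k,a}(e)}$ at $(k,a)$. Let $\eta_u$ have coordinate $2^{k/2}\eta_{u,k}$ at
$(k,a)$ if $a\equiv j(u)\pmod k$, and zero coordinates elsewhere. Then
\[
\|z_e\|^2\le\sum_{k\ge1}k2^{-k}=2,\qquad
\|\eta_u\|^2\le\sum_{k\ge1}2^k(12\ep_k)^2=24^2.
\]
The required identity follows from $b_u=\sum_kc_{u,k}$.
\end{proof}

\section{Metric spaces with smooth covers}\label{S:Smooth}

In the next definition $\omega(x,y)$ plays the role of the vector $y-x$, and $A_u$ that of the gradient
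of $u$. The map $\omega$ need not be additive along chains of points, but it must be the same at all
scales.

\begin{definition}\label{D:Smooth}
A metric space $M$ has {\it smooth covers} if there are $C\ge1$, $m,r\in\mathbb{N}$, and a map
$\omega:M\times M\to\R^r$ with $|\omega(x,y)|\le Cd(x,y)$, for which the following holds.

For each $t>0$ there are families $\mcu_1(t),\dots,\mcu_m(t)$ of functions $u:M\to[0,1]$. Each $u$ comes
with a map $A_u:M\to\R^r$ and a set $S_u$ outside which both $u$ and $A_u$ vanish. These satisfy:
\begin{itemize}
\item[{\bf I.}] $\diam S_u\le Ct$. If $u\ne u'$ belong to the same family, then $d(x,x')>t$ for all
$x\in S_u$ and $x'\in S_{u'}$.
\item[{\bf II.}] For each $x\in M$, one of the families contains a function $u$ with $u(x)=1$.
\item[{\bf III.}] $|A_u|\le C/t$, and whenever $d(x,y)\le t$,
\begin{gather*}
|A_u(y)-A_u(x)|\le Cd(x,y)/t^2,\\
|u(y)-u(x)-\langle A_u(x),\omega(x,y)\rangle|\le Cd(x,y)^2/t^2.
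\end{gather*}
\end{itemize}
\end{definition}

Subsets of $M$ inherit this property with the same $C$, $m$ and $r$.

\begin{theorem}\label{T:Smooth}
Let $M$ have smooth covers, and let $Z$ be any nonreflexive Banach space. Then each finite subset of $M$
embeds into a quotient of $\ell_2(Z)$ with distortion at most $1400\,m\sqrt r\,C^4$.

Consequently, for each admissible pair $(p,q)$, the space $M$ embeds with the same distortion bound into a
Banach space of type $p$ and cotype $q$.
\end{theorem}

\begin{proof}
Assume first that $M$ is finite. Use the families at the scales $t_j=(4C)^j$, $j\in\Z$, and discard the
functions with empty $S_u$. For $u\in\mcu_i(t_j)$ write $t_u=t_j$ and call $i$ the {\it color} of $u$. We
factor the slopes of the functions $t_uu$.

For $(x,y)\in E$ and $\delta=d(x,y)$, define $\rho_u(x,y)$ by
\begin{equation}\label{E:Split}
\frac{t_u(u(y)-u(x))}{\delta}
=\1_{\{\delta\le t_u\}}\Big\langle t_uA_u(x),\frac{\omega(x,y)}{\delta}\Big\rangle+\rho_u(x,y).
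\end{equation}
If $\delta\le t_u$, then $|\rho_u(x,y)|\le C\delta/t_u$ by {\bf III}. If $\delta>t_u$, then
$|\rho_u(x,y)|\le t_u/\delta$. Moreover, $\rho_u(x,y)=0$ unless $S_u$ contains $x$ or $y$. By {\bf I}, this
happens for at most two functions of each color and scale. Summing two geometric series of ratio at most
$1/4$, we get
\begin{equation}\label{E:Error}
\sum_u|\rho_u(x,y)|\le2m\cdot\frac43(C+1)\le6mC.
\end{equation}

Fix a color $i$ and a coordinate $h\in\{1,\dots,r\}$. For $u$ of color $i$, let $b_u$ be the $h$-th
coordinate of $t_uA_u/(2C)$. Conditions (a) and (b) of Section \ref{S:Factor} follow from {\bf I}.
Condition (c) follows from {\bf III} when $d(x,y)\le t_u$, and from $|b_u|\le1/2$ otherwise. So Lemma
\ref{L:Factor} provides vectors $z_{xy}^{i,h}$ and functionals $\eta_u^h$.

Let $W$ be the $\ell_2$-sum of $mr$ copies of $\ell_2(Z)$ and of the Hilbert space with coordinates indexed
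by all the functions $u$. Put
\[
w_{xy}=\Big(\Big(\frac{\omega_h(x,y)}{\delta}\,z_{xy}^{i,h}\Big)_{i,h},\ (\rho_u(x,y))_u\Big).
\]
For $u$ of color $i$, let $w_u^*$ act as $2C\eta_u^h$ on the summand $(i,h)$ for each $h$. Let it act as the
$u$-th coordinate functional on the Hilbert space, and as zero on the other summands. By \eqref{E:Split},
$w_u^*(w_{xy})$ is the slope of $t_uu$ at $(x,y)$. By Lemma \ref{L:Factor} and \eqref{E:Error},
\[
\|w_{xy}\|^2\le2mC^2+36m^2C^2\le(7mC)^2,\qquad
\|w_u^*\|^2\le r(48C)^2+1\le r(49C)^2.
\]
The space $W$ is isometric to a subspace of $\ell_2(Z)$. By the Hahn--Banach theorem, the slopes factor
through $\ell_2(Z)$ with $\alpha=7mC$ and $\beta=49C\sqrt r$.

Next we check that the functions $t_uu$ separate points. Given $x\ne y$, choose $j$ with
$Ct_j<d(x,y)\le Ct_{j+1}$. By {\bf II}, some $u$ of scale $t_j$ has $u(x)=1$. By {\bf I}, $u(y)=0$. Hence
\[
t_u|u(y)-u(x)|=t_j\ge\frac{d(x,y)}{4C^2}.
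\]
Proposition \ref{P:Slopes} now gives an embedding into a quotient of $\ell_2(Z)$ with distortion at most
$4C^2\alpha\beta\le1400\,m\sqrt r\,C^4$.

For general $M$, choose $Z$ by Theorem \ref{T:PX}. For each finite set $M_0\subset M$ containing $O$, take
the embedding $F_{M_0}$ just constructed, so that $F_{M_0}(O)=0$. By Theorem \ref{T:Quot}, the target spaces
have type $p$ and cotype $q$ with uniform constants. So does their ultraproduct along an ultrafilter that
refines the order filter of finite sets. The map $x\mapsto(F_{M_0}(x))_{M_0}$ is the required embedding.
\end{proof}

\section{Lipschitz light maps and buildings}\label{S:Light}

\begin{proposition}\label{P:Light}
The space $\R^n$ has smooth covers. If $N$ has smooth covers and $\varphi:M\to N$ is Lipschitz light, then
$M$ has smooth covers.
\end{proposition}

\begin{proof}
On $\R^n$ take $\omega(x,y)=y-x$. Fix a smooth function $\psi:\R^n\to[0,1]$ that equals $1$ on $[0,1]^n$ and
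is supported in $(-1,2)^n$. Use the functions $\psi(x/t-z)$, $z\in\Z^n$, together with their gradients. Divide
them into $5^n$ families according to $z$ modulo $5$.

For the second assertion, let $\varphi$ be $\lambda$-Lipschitz, where $\lambda\ge1$. Put
$\omega_M(x,y)=\omega_N(\varphi(x),\varphi(y))$. Given $t>0$, consider the families on $N$ at scale $\lambda t$.
For each function $u$ in these families and each $t$-component $K$ of $\varphi^{-1}(S_u)$, define
\[
u_K=\1_K\cdot(u\circ\varphi),\qquad A_{u_K}=\1_K\cdot(A_u\circ\varphi),\qquad S_{u_K}=K.
\]
Give $u_K$ the color of $u$. Condition {\bf II} is clear.

The set $K$ lies in a $C\lambda t$-component of $\varphi^{-1}(S_u)$. Therefore $\diam K\le cC\lambda t$. Points
of different components for the same $u$ are more than $t$ apart, by definition. For different functions of the
same color, the same conclusion follows from the Lipschitz condition. Thus {\bf I} holds.

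Finally, let $d(x,y)\le t$. If neither point belongs to $K$, then $u_K$ and $A_{u_K}$ vanish at both. If one of
them belongs to $K$, then the other lies either in $K$ or outside $\varphi^{-1}(S_u)$. In that case $u_K$ and
$A_{u_K}$ agree with $u\circ\varphi$ and $A_u\circ\varphi$ at both points. So {\bf III} follows from the same
condition on $N$.
\end{proof}

Every Euclidean building of rank $n$ admits a Lipschitz light map into $\R^n$. This was shown by David
\cite{Dav21}, on the basis of \cite[Section 3]{LS05}. Proposition \ref{P:Light} and Theorem \ref{T:Smooth}
therefore prove part {\bf (2)} of Theorem \ref{T:Main}.

\section{Connected Lie groups}\label{S:Lie}

Each Lie group is given a left-invariant Riemannian metric and a left Haar measure. We write $|g|_G$ for the
distance from $g$ to the identity in $G$. A simply connected solvable Lie group is {\it triangulable} if all
operators $\operatorname{ad}X$ on its Lie algebra have real spectrum. We use the following known facts.

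\begin{itemize}
\item[{\bf F1.}] Every connected Lie group is quasi-isometric to a triangulable group
\cite[Lemma 6.7]{Cor08}.

\item[{\bf F2.}] A triangulable group $G$ has a closed connected nilpotent normal subgroup $R$, its exponential
radical, such that $G/R$ is nilpotent and $|g|_G\le c\log(2+|g|_R)$ for some $c$ and all $g\in R$. This is due to
Guivarc'h and Osin, see \cite{Osi02} and \cite[Section 6]{Cor08}.

\item[{\bf F3.}] A connected Lie group has finite asymptotic Assouad--Nagata dimension \cite{HP13}. That is,
there are $m$ and $c$ such that, for each $s\ge1$, the group is covered by $m$ families of sets of diameter at
most $cs$, and distinct sets of one family are more than $s$ apart.
\end{itemize}

For a smooth compactly supported function $\mu$ on a Lie group and an element $X$ of its Lie algebra, put
\[
(\lambda(X)\mu)(k)=\frac{d}{ds}\Big|_{s=0}\mu(\exp(-sX)k).
\]
Then $\lambda$ is a representation of the Lie algebra, and $\int\lambda(X)\mu=0$.

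\begin{lemma}\label{L:Nilp}
Let $N$ be a simply connected nilpotent Lie group. There is $C_0$ such that, for each $T\ge1$, some smooth
probability density $\nu_T$ supported in $\{|k|_N\le C_0T\}$ satisfies
\[
\|\lambda(X)\nu_T\|_1\le\frac{C_0|X|}{T},\qquad
\|\lambda(Y)\lambda(X)\nu_T\|_1\le\frac{C_0|X||Y|}{T^2}
\]
for all $X,Y$ in the Lie algebra of $N$.
\end{lemma}

\begin{proof}
Identify $N$ with its Lie algebra $\mathfrak n$ through the exponential map. Haar measure then becomes Lebesgue
measure. Let $\mathfrak n=\mathfrak n^1\supset\mathfrak n^2\supset\dots$ be the lower central series, and let
$V_i$ be the orthogonal complement of $\mathfrak n^{i+1}$ in $\mathfrak n^i$. Let $\delta_T$ act on $V_i$ as
multiplication by $T^i$.

Fix a smooth probability density $\nu$ supported in the unit ball of $\mathfrak n$, and put
$\nu_T=(\det\delta_T)^{-1}\nu\circ\delta_T^{-1}$. The assertion about its support is Guivarc'h's estimate for
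the word length in nilpotent groups \cite{Gui73}.

Since $[\mathfrak n^i,\mathfrak n^j]\subset\mathfrak n^{i+j}$, the brackets
$[X,Y]_T=\delta_T^{-1}[\delta_TX,\delta_TY]$ have structure constants bounded uniformly in $T\ge1$. Let $N_T$ be
the corresponding group, and let $\lambda_T$ be the analogue of $\lambda$ for $N_T$. By the
Baker--Campbell--Hausdorff formula, $\lambda_T(X)$ is a vector field whose coefficients are polynomials of bounded
degree. The coefficients of these polynomials are $O(|X|)$, uniformly in $T$.

The map $\delta_T$ is an isomorphism from $N_T$ onto $N$. Hence
\begin{gather*}
\|\lambda(X)\nu_T\|_1=\|\lambda_T(\delta_T^{-1}X)\nu\|_1,\\
\|\lambda(Y)\lambda(X)\nu_T\|_1=\|\lambda_T(\delta_T^{-1}Y)\lambda_T(\delta_T^{-1}X)\nu\|_1.
\end{gather*}
It remains to note that $|\delta_T^{-1}X|\le|X|/T$.
\end{proof}

In the next statement, elements of the Lie algebra $\mathfrak g$ of $G$ act on functions as left-invariant vector
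fields.

\begin{proposition}\label{P:Smoothing}
Let $G$ be triangulable. There is $C_1\ge1$ such that, for each $t\ge1$ and each $1$-Lipschitz function $f$ on $G$,
there is a smooth function $g$ on $G$ with
\[
|g-f|\le C_1t,\qquad |Xg|\le C_1|X|,\qquad |YXg|\le\frac{C_1|X||Y|}{t}\qquad(X,Y\in\mathfrak g).
\]
\end{proposition}

\begin{proof}
Let $R$ be as in {\bf F2}, and let $\mathfrak r$ be its Lie algebra. Let $\mathfrak h$ be a Cartan subalgebra of
$\mathfrak g$. It is nilpotent. Its image in the nilpotent algebra $\mathfrak g/\mathfrak r$ is a Cartan subalgebra,
so $\mathfrak g=\mathfrak h+\mathfrak r$. Let $H$ be the connected subgroup corresponding to $\mathfrak h$. Both $H$
and $R$ are closed and simply connected, because $G$ is simply connected and solvable. Give them the induced
Riemannian metrics.

Consider the semidirect product $\widetilde G=H\ltimes R$ with multiplication
\[
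(h,k)(h',k')=(hh',\ h'^{-1}kh'\,k').
\]
The product measure $dh\,dk$ is a left Haar measure on $\widetilde G$. The map $\pi(h,k)=hk$ is a homomorphism onto
$G$.

Take $C_0$ valid in Lemma \ref{L:Nilp} for both $H$ and $R$. There is $a$ such that $\|\Ad(h^{-1})\|\le e^{at}$
whenever $h\in H$ and $|h|_H\le C_0t$. Put $T=t^2e^{at}$ and
\[
\mu(h,k)=\nu_t^H(h)\,\nu_T^R(k).
\]
Below, the constants implied by $O(\cdot)$ depend only on $G$. By {\bf F2}, on the support of $\mu$ we have
\begin{equation}\label{E:Support}
|\pi(h,k)|_G\le C_0t+c\log(2+C_0T)=O(t).
\end{equation}

Let $X,X'$ belong to the summand $\mathfrak h$ of the Lie algebra of $\widetilde G$, and let $V,V'$ belong to the
summand $\mathfrak r$. Assume that all four have norm at most $1$. The multiplication rule gives
\begin{align*}
\lambda(X)\mu&=(\lambda(X)\nu_t^H)(h)\cdot\nu_T^R(k),\\
\lambda(V)\mu&=\nu_t^H(h)\cdot(\lambda(\Ad(h^{-1})V)\nu_T^R)(k).
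\end{align*}
Thus $\lambda(V)$ differentiates only in the variable $k$. By Lemma \ref{L:Nilp} and the choice of $T$,
\begin{gather*}
\|\lambda(X)\mu\|_1=O(t^{-1}),\qquad \|\lambda(V)\mu\|_1=O(t^{-2}),\qquad
\|\lambda(X')\lambda(X)\mu\|_1=O(t^{-2}),\\
\|\lambda(V)\lambda(X)\mu\|_1=O(t^{-3}),\qquad \|\lambda(V')\lambda(V)\mu\|_1=O(t^{-4}).
\end{gather*}
Furthermore, $\lambda(X)\lambda(V)=\lambda(V)\lambda(X)+\lambda([X,V])$ and $[X,V]\in\mathfrak r$. So
$\|\lambda(X)\lambda(V)\mu\|_1=O(t^{-2})$. Hence, for all $U,U'$ in the Lie algebra of $\widetilde G$,
\begin{equation}\label{E:Folner}
\|\lambda(U)\mu\|_1=O(|U|/t),\qquad \|\lambda(U')\lambda(U)\mu\|_1=O(|U||U'|/t^2).
\end{equation}

Define $g(x)=\int_{\widetilde G}f(x\pi(z))\mu(z)\,dz$. By \eqref{E:Support}, $|g-f|=O(t)$. For
$z_0\in\widetilde G$, left invariance of the measure gives
\[
g(x\pi(z_0))=\int f(x\pi(z))\,\mu(z_0^{-1}z)\,dz.
\]
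Since $\pi$ is a submersion, $g$ is smooth. Let $\sigma$ be a linear right inverse of the differential of $\pi$ at
the identity. Differentiating, and using that derivatives of $\mu$ have integral zero, we obtain for
$X,Y\in\mathfrak g$
\begin{align*}
Xg(x)&=\int\big(f(x\pi(z))-f(x)\big)\,(\lambda(\sigma X)\mu)(z)\,dz,\\
YXg(x)&=\int\big(f(x\pi(z))-f(x)\big)\,(\lambda(\sigma Y)\lambda(\sigma X)\mu)(z)\,dz.
\end{align*}
By \eqref{E:Support}, the first factor in each integrand is $O(t)$ on the support of $\mu$. Now \eqref{E:Folner}
completes the proof.
\end{proof}

\begin{proposition}\label{P:Net}
Let $G$ be triangulable, and let $M\subset G$ be a set whose points are at mutual distances at least $1$. Then $M$
has smooth covers.
\end{proposition}

\begin{proof}
Let $X_1,\dots,X_r$ be an orthonormal basis of $\mathfrak g$. For $x,y\in G$ choose a minimizing geodesic $\gamma$
from $x$ to $y$, parametrized by arc length. Write $\gamma'(s)=\sum_ha_h(s)X_h(\gamma(s))$ and put
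\[
\omega(x,y)=\int_0^{d(x,y)}a(s)\,ds.
\]
Then $|\omega(x,y)|\le d(x,y)$.

For $t<1$, use one family consisting of the indicators of the points of $M$, with $A_u=0$.

For $t\ge1$, take the families of sets given by {\bf F3} for $s=(6C_1+1)t$. Fix a smooth function
$\theta:\R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. For each set $U$ of the cover, apply
Proposition \ref{P:Smoothing} to $f=\max\{3C_1t-d(\cdot,U),0\}$. With the resulting function $g$, put
\[
u=\theta\Big(\frac{g}{C_1t}\Big),\qquad A_u=(X_1u,\dots,X_ru),\qquad S_u=\{f>0\}.
\]
On $U$ we have $g\ge2C_1t$, so $u=1$ there. Outside $S_u$ we have $g\le C_1t$, so $u$ and $A_u$ vanish there. This
gives {\bf I} and {\bf II}.

By the chain rule, $X_hu=O(1/t)$ and $X_{h'}X_hu=O(1/t^2)$. Hence $|A_u|=O(1/t)$, and $A_u$ is $O(1/t^2)$-Lipschitz on
$G$. Finally,
\[
u(y)-u(x)-\langle A_u(x),\omega(x,y)\rangle
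=\int_0^{d(x,y)}\langle A_u(\gamma(s))-A_u(x),a(s)\rangle\,ds,
\]
and the right-hand side is $O(d(x,y)^2/t^2)$. Thus {\bf III} holds. Restricting everything to $M$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}, part {\bf (1)}]
The identity component of the isometry group of $M$ is a Lie group acting properly and transitively on $M$. By this and
{\bf F1}, $M$ is quasi-isometric to a maximal $1$-separated subset of a triangulable group. Proposition \ref{P:Net} and
Theorem \ref{T:Smooth} give a space $X$ of type $p$ and cotype $q$, a map $F:M\to X$, and $\kappa\ge1$ such that
\[
d(x,y)/\kappa-\kappa\le\|F(x)-F(y)\|\le\kappa\, d(x,y)+\kappa.
\]
It remains to correct this map at bounded distances.

Let $\mathcal N$ be a maximal $1$-separated subset of $M$. By homogeneity and comparison of volumes, the number of points
of $\mathcal N$ in a ball is bounded in terms of its radius. Put $\psi_z(x)=\max\{2-d(x,z),0\}$ for $z\in\mathcal N$. Then
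$\sum_z\psi_z\ge1$, and the functions $\phi_z=\psi_z/\sum_{z'}\psi_{z'}$ are uniformly Lipschitz. Define
$F_0=\sum_z\phi_zF(z)$, so that $\|F_0-F\|\le3\kappa$. We have
\[
F_0(y)-F_0(x)=\sum_z(\phi_z(y)-\phi_z(x))(F(z)-F(x)).
\]
When $d(x,y)\le1$, this sum has a bounded number of nonzero terms, each of norm $O(d(x,y))$. Since $M$ is geodesic, $F_0$
is Lipschitz. Also, there is $R_0$ such that $\|F_0(x)-F_0(y)\|\ge d(x,y)/(2\kappa)$ whenever $d(x,y)\ge R_0$.

The closed ball of radius $R_0+1$ about $O$ is compact. By Whitney's embedding theorem and a cutoff, there is a smooth
compactly supported map $\Phi:M\to\R^n$ that is bilipschitz on this ball. For each $z\in\mathcal N$ choose an isometry
$\tau_z$ of $M$ taking $z$ to $O$. Put
\[
F_1(x)=(\Phi(\tau_zx))_{z\in\mathcal N}\in\ell_2.
\]
Only a bounded number of coordinates are nonzero at any point, so $F_1$ is Lipschitz. If $d(x,y)\le R_0$, choose
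$z\in\mathcal N$ within distance $1$ of $x$. The $z$-th coordinate shows that $\|F_1(x)-F_1(y)\|$ is at least a fixed
multiple of $d(x,y)$. Thus $(F_0,F_1)$ is a bilipschitz embedding into $X\oplus_2\ell_2$, which has type $p$ and cotype $q$.
\end{proof}

\section{Discrete groups and their quotients}\label{S:Groups}

\begin{proof}[Proof of Theorem \ref{T:Main}, part {\bf (3)}]
By parts {\bf (1)} and {\bf (2)}, the group $\Gamma$ has a quasi-isometric embedding $F$ into a finite direct sum $X$ of
spaces of type $p$ and cotype $q$. Distinct points of $\Gamma$ are at distance at least $1$, so $F$ is Lipschitz. The map
$x\mapsto(F(x),\1_x)$ is then a bilipschitz embedding into $X\oplus_2\ell_2(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Action}]
Let $F:\Gamma\to X$ be the embedding from Theorem \ref{T:Main}, for a left-invariant word metric. The group $\Gamma$ is
amenable, so it has a right-invariant mean $\mathfrak m$. On bounded functions $h:\Gamma\to X$ consider the seminorm
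$\mathfrak m(\|h(\cdot)\|^2)^{1/2}$, and let $Y$ be the associated Banach space. Apply the type and cotype inequalities of
$X$ pointwise, and then use Minkowski's inequality together with $p\le2\le q$. This shows that $Y$ has type $p$ and cotype
$q$.

The operators $(\tau(g)h)(x)=h(xg)$ form an isometric representation of $\Gamma$ on $Y$. The functions
$b(g)(x)=F(xg)-F(x)$ are bounded and satisfy $b(gg')=\tau(g)b(g')+b(g)$. Therefore $g\cdot h=\tau(g)h+b(g)$ is an action by
affine isometries. Since $d(x,xg)$ equals the word length of $g$ for every $x$, the norm $\|b(g)\|_Y$ is comparable to that
length. So the orbit map $b$ is bilipschitz.

The metric $\|b(g)-b(g')\|_Y$ is left-invariant, and $b$ is an isometric embedding for it. The functions $y^*\circ b$ with
$\|y^*\|\le1$ form the required set $\mk$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Laf}]
The group $\Gamma$ is quasi-isometric to the Bruhat--Tits building of $SL_3$. By Theorem \ref{T:Main}, it has a bilipschitz
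embedding into a space of type $2$. Choose $R_n\to\infty$ so that $\Gamma_n$ contains no nontrivial element of length at most
$4R_n$. Then each ball of radius $R_n$ in $G_n$ is isometric to the ball of the same radius in $\Gamma$.
\end{proof}

\end{document}
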